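\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{amscd}
\usepackage{hyperref}

\title[Termination of flips]
{Termination of flips for arithmetic varieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
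\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that every minimal model program of general type terminates in mixed characteristic, in any dimension and for all residue characteristics, provided that the initial klt pair has a log resolution.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Minimal models of arithmetic surfaces go back to Lichtenbaum and Shafarevich. Tanaka established the log minimal model program for excellent surfaces \cite{Tan18}, with a view to higher dimensional schemes over $\Spec \Z$. That program is now available for threefolds with residue characteristics greater than five (\cite{BMP23}, see also \cite{TY23}), and parts of it are known for fourfolds, assuming resolution of singularities (\cite{HW23}, \cite{XX}, \cite{Wal26}).

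This paper treats the termination of the program in arbitrary dimension. Our main result is the following.

\begin{thm}[Theorem~\ref{t-termination}]\label{intro-termination}
Let $B$ be the spectrum of an excellent Dedekind domain of characteristic zero whose closed points have perfect residue fields of positive characteristic. Let $S$ be a quasi-projective $B$-scheme whose closed points lie over closed points of $B$. Let $X\to S$ be a projective morphism from an integral normal $\Q$-factorial scheme which is flat over $B$, and let $\Delta$ be an effective $\R$-divisor on $X$. Assume that
\begin{enumerate}
\item $(X,\Delta)$ is klt and has a projective log resolution, and
\item one of $K_X+\Delta$ and $-(K_X+\Delta)$ is big over $S$.
\end{enumerate}
Then every sequence
$$X=X_0\dashrightarrow X_1\dashrightarrow X_2\dashrightarrow\cdots$$
of $(K_X+\Delta)$-flips and divisorial contractions between $\Q$-factorial projective $S$-schemes is finite.
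\end{thm}

The condition on $S$ always holds when $B=\Spec\Z$, and it holds for any $B$ when $S$ is projective over $B$. Condition (2) is automatic when $X\to S$ is birational. No rule is imposed on the choice of the extremal rays.

For pairs of general type we obtain more.

\begin{thm}[Theorem~\ref{t-finite}]\label{intro-finite}
In the situation of Theorem~\ref{intro-termination}, assume that $K_X+\Delta$ is big over $S$. Then there are only finitely many $(K_X+\Delta)$-non-positive birational contractions from $X$ to $\Q$-factorial normal projective $S$-schemes. In particular, $(X,\Delta)$ has at most finitely many $\Q$-factorial minimal models over $S$.
\end{thm}

For example, both theorems apply, with $\Delta=0$, to any regular integral scheme which is flat and projective over $\Z$ or $\Z_p$ and has generic fibre of general type.

\begin{rem}
Only the initial pair is required to have a log resolution, and nothing of this kind is assumed about the $X_i$. We do not construct flips or contractions. Nor do we treat the case where only $\Delta$ is big, which is known over $\mathbb C$ by \cite{Has26}.
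\end{rem}

\subsection{Proof of Theorem~\ref{intro-termination}}

We fix a large effective divisor $\Gamma$ on $X$ and denote its transform on $X_i$ by $\Gamma_i$. Bigness yields a number $\delta>0$ such that every pair $(X_i,\delta\Gamma_i)$ has discrepancies at least those of a single mildly singular pair on the log resolution. The core of the paper is a local consequence of this fact (Theorem~\ref{t-small} and Theorem~\ref{t-denominator}). After an unramified extension of the base, there is an integer $C$, depending only on $\delta$ and the dimension, with the following properties.
\begin{enumerate}
\item[(a)] Each closed point of $X_i$ is the centre of a prime divisor $E$ along which $\Gamma_i$ has multiplicity at most $C$.
\item[(b)] The multiplicity of a component of $\Gamma_i$ along any vertical prime divisor over $X_i$ lies in $\frac1C\Z$.
\end{enumerate}

Given two models $X_i$ and $X_j$, we apply (a) at a point where $X_j\dashrightarrow X_i$ is undefined. The difference of the multiplicities along $E$, computed on the two models, is a linear form that separates their ample cones. By (a) and (b), this form belongs to a fixed finite set. Finitely many hyperplanes cannot separate infinitely many cones.

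To prove (a) and (b), we move a smooth point of the generic fibre into the given point and take the limits $\fb_\lambda$ of the powers of its ideal. Their colengths are the same as on a regular scheme, whatever the singularity. We show that $\Gamma_i$ has bounded order with respect to $\fb_\bullet$ (Proposition~\ref{p-order}), and then count lengths. The only deep input is Bhatt's vanishing theorem (Theorem~\ref{t-Bhatt}).

\subsection{Related results}

Over $\mathbb C$, termination with scaling for klt pairs of general type is due to \cite{BCHM}. Han--Qi--Zhuang \cite{HQZ25} observed that bigness bounds local volumes from below along an arbitrary program, and they deduced bounds for Cartier indices and minimal log discrepancies by local K-stability theory. Statements (a) and (b) are modelled on their theorem. Termination of arbitrary programs of general type was then proved up to dimension five in \cite{HLZ25}, and in all dimensions by Hashizume \cite{Has26}, whose proof also passes through a finiteness theorem for small models. We use none of these results, nor any cone or contraction theorem. As far as we know, earlier termination theorems in mixed characteristic are confined to dimension at most four.

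The stable traces of Section~\ref{s-extension} are versions of the spaces $\mathbf B^0$ and $T^0$ of \cite{BMP23} and \cite{TY23}, and Proposition~\ref{p-lift} is a Koszul form of the lifting theorem in \cite[Section 7]{BMP23}. For test ideals in mixed characteristic, see \cite{MS21}, \cite{HLS} and \cite{BMP24}. Proposition~\ref{p-valuation} is an analogue of the approximation theorems of Demailly and of \cite{ELS03}. Specialising ideals from nearby points is familiar from the study of local volumes \cite{BL21}.

\section{Preliminaries}

\subsection{Notation}\label{ss-notation}

Our terminology for pairs is that of \cite{KM98} and \cite{Tan18}. We also use the following conventions.

\begin{itemize}
\item $V$ denotes a complete discrete valuation ring of mixed characteristic with algebraically closed residue field $k$ and fraction field $F$.
\item A {\em $V$-variety} is an integral flat quasi-projective $V$-scheme. A {\em special point} is a closed point of the special fibre.
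\item An {\em alteration} is a projective, surjective and generically finite morphism from an integral normal scheme. Function fields are taken inside a fixed algebraic closure, so the alterations of a given scheme form a cofiltered system.
\item The pull-back of an $\R$-Cartier divisor $D$ is again written $D$. If a discrete valuation $v$ has a centre, then $D(v)$ is the value of $v$ on a local equation of $D$, extended linearly in $D$. For a prime divisor $E$ on a birational model, we set $D(E):=D(\ord_E)$.
\item For $\R$-Cartier divisors $D$ and $D'$ on two birational projective $S$-schemes, $D\preceq D'$ means that $D\leq D'$ on a normal model dominating both. Then $D(v)\leq D'(v)$ for every $v$ having a centre on these schemes.
\item For a non-zero fractional ideal $\fa$, the divisor $\dv\fa$ is defined by $\fa\MO_W=\MO_W(-\dv\fa)$ on any normal model $W$ where $\fa\MO_W$ is invertible.
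\end{itemize}

\subsubsection{Canonical divisors}

Canonical sheaves are taken relative to $V$ or $B$. All our function fields have characteristic zero. We fix a non-zero rational differential form $\omega_0$ of top degree and define $K_W$ by $\omega_W=\MO_W(K_W)\,\omega_0$, simultaneously on all normal birational models and their alterations. The trace map of duality is then the trace $\Tr$ of function fields. For an alteration $W\to W_0$ of a normal scheme and a $\Q$-Cartier $\Q$-divisor $M$ on $W_0$, a check in codimension one gives
\begin{equation}\label{e-trace}
\Tr H^0(W,K_W+M)\subset H^0(W_0,K_{W_0}+\lceil M\rceil).
\end{equation}
Equality holds if $W_0$ and $W$ are spectra of discrete valuation rings finite over $V$ and $M$ is integral on $W$ (\cite[Ch.~III, Proposition 7]{Ser79}).

\subsection{Dominated pairs}

\begin{dfn}\label{d-mild}
Let $Y$ be a regular $V$-variety and let $\Theta$ be an effective $\Q$-divisor on $Y$. We call $(Y,\Theta)$ {\em mild} if at each special point $y$ there are a regular system of parameters $y_1,\dots,y_d$ and positive integers $r_1,\dots,r_d$ such that, near $y$,
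$$\Theta\leq\sum_{a=1}^d\Bigl(1-\frac1{r_a}\Bigr)\dv y_a+\Theta',$$
where $\Theta'$ is an effective $\Q$-divisor whose pull-back to the regular local ring $\MO_{Y,y}[y_1^{1/r_1},\dots,y_d^{1/r_d}]$ has multiplicity less than one.
\end{dfn}

If $(Y,\Theta)$ is mild, then so is $\bigl(Y\times\mathbb P^1,\ \Theta+(1-\frac1r)([0]+[\infty])\bigr)$ for every positive integer $r$.

\begin{dfn}\label{d-dominated}
Let $U$ be a normal affine $V$-variety such that $K_U$ is $\Q$-Cartier, and let $\Xi$ be an effective $\Q$-Cartier $\Q$-divisor on $U$. We call $(U,\Xi)$ {\em dominated} if there are a mild pair $(Y,\Theta)$, a projective birational morphism $W\to U$ with $W$ normal, and a birational morphism $W\to Y$, such that $K_U+\Xi\leq K_Y+\Theta$ on $W$.
\end{dfn}

This property passes to affine open subsets of $U$.

\subsection{Arcs}

An {\em arc} on a $V$-variety $U$ is a $V$-morphism $z:\Spec V'\to U$, where $V'$ is the ring of integers of a finite extension $F'$ of $F$. Its {\em centre} is the image of the closed point. Since $k$ is algebraically closed, $V'=V[\pi]$ for any uniformiser $\pi$ of $V'$. We write $v_z$ for the valuation of $F'$ with $v_z(\pi)=1$. We apply it to functions, ideals and $\Q$-Cartier divisors by restriction along $z$.

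\begin{lem}\label{l-arc}
Let $U$ be a normal $V$-variety and let $E$ be a prime divisor over $U$ whose centre lies in the special fibre. Let $f_1,\dots,f_m$ be non-zero rational functions and let $U^\circ$ be a dense open subset of the generic fibre. Then there is an arc $z$, with generic point in $U^\circ$ and centre in the image of $E$, such that $v_z(f_i)=\ord_E(f_i)$ for all $i$.
\end{lem}

\begin{proof}
Take a normal model $W\to U$ on which $E$ is a divisor, and a general closed point $w\in E$. Near $w$, both $W$ and $E$ are regular, $W\setminus E$ maps into $U^\circ$, and $\dv f_i=\ord_E(f_i)E$. Take a germ of a regular curve through $w$ transversal to $E$. It is flat and quasi-finite over $V$, hence finite since $V$ is henselian. This is the required arc.
\end{proof}

\section{Extension theorems}\label{s-extension}

\subsection{Stable traces}

Let $(R,\m)$ be either $V$ or the local ring of a $V$-variety at a special point. Let $W_0$ be an integral normal projective $R$-scheme which is flat over $V$. For a $\Q$-Cartier $\Q$-divisor $M$ on $W_0$, we set
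$$I(W_0,M):=\bigcap_W\ \bigl(\Tr H^0(W,K_W+M)\bigr)\otimes_R\widehat R\ \subset\ K(W_0)\otimes_R\widehat R,$$
where $W$ runs over the alterations of $W_0$ on which $M$ is Cartier. Any cofinal family of alterations gives the same intersection. Thus $I(W_0,M)$ increases with $M$ and is unchanged on passing to a higher birational model. By means of $\omega_0$, we also regard its elements as differential forms.

We write $H^i_\m(W,-)$ for the cohomology of $R\Gamma_\m R\Gamma(W,-)$.

\begin{thm}[{\cite{Bha20}, \cite[Corollary 3.7]{BMP23}}]\label{t-Bhatt}
Let $(R,\m)$ be an excellent local domain of positive residue characteristic. Let $W\to\Spec R$ be a proper surjective morphism from an integral scheme, and let $W^+$ be the absolute integral closure of $W$. If $L$ is a big and semi-ample invertible sheaf on $W$, then $H^i_\m(W^+,L^{-1})=0$ for $i<\dim W$.
\end{thm}

Bigness is relative to $R$, so it is automatic if $W$ is generically finite over $R$.

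\begin{prop}\label{p-lift}
Let $R$ and $W_0$ be as at the beginning of this subsection, and assume that $W_0$ dominates $\Spec R$. Let $L$ be a semi-ample Cartier divisor and let $M$ be a big and semi-ample $\Q$-divisor on $W_0$. Let $\zeta\notin\Supp L\cup\Supp M$ be a regular point of characteristic zero at which $s_1,\dots,s_c\in H^0(W_0,L)$ form a regular system of parameters. Let $Z_0$ be the normalisation of $\overline{\{\zeta\}}$, and define
$$\Res:\omega_{W_0,\zeta}\to\omega_{Z_0,\zeta},\qquad \alpha\wedge ds_1\wedge\dots\wedge ds_c\mapsto\alpha|_{Z_0}.$$
Then $I(Z_0,M)\subset\Res I(W_0,M+cL)$.
\end{prop}

\begin{proof}
Set $d:=\dim W_0$. Choose a Cartier divisor $M_0\geq M$ with $\zeta\notin\Supp M_0$. Choose a valuation ring of the algebraic closure of $K(W_0)$ that dominates $\MO_{W_0,\zeta}$ and whose residue field is algebraic over $\kappa(\zeta)$. For each alteration $W\to W_0$, the normalised closure $Z_W$ of its centre is an alteration of $Z_0$. We use the symbols $W_\infty$ and $Z_\infty$ for direct limits of cohomology over the $W$ and the $Z_W$.

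Let $\mathcal K$ be the Koszul complex of $s_1,\dots,s_c$, whose term in degree $-j$ is a direct sum of copies of $\MO(-jL)$. On each $W$ it maps to $\MO_W(-cL)[c]$ and to $\MO_{Z_W}$. We get a commutative diagram
{\small
$$\begin{CD}
H^d_\m(W_0,-M_0-cL) @<{a}<< H^{d-c}_\m(W_0,\mathcal K(-M_0)) @>{b}>> H^{d-c}_\m(Z_0,-M_0)\\
@VVV @VVV @VVV\\
H^d_\m(W_\infty,-M-cL) @<{a_\infty}<< H^{d-c}_\m(W_\infty,\mathcal K(-M)) @>>> H^{d-c}_\m(Z_\infty,-M).
\end{CD}$$}%
Applying Theorem~\ref{t-Bhatt} to each $W$ and taking the limit, we have $H^i_\m(W_\infty,-M-jL)=0$ for $i<d$ and $j\geq0$. Hence $a_\infty$ is injective.

By a functional we mean an $R$-linear map to the injective hull of $R/\m$. By local duality and Grothendieck duality, the functionals on the upper left and upper right terms form the modules
$$H^0(W_0,K_{W_0}+M_0+cL)\otimes\widehat R\quad\text{and}\quad H^0(Z_0,K_{Z_0}+M_0)\otimes\widehat R.$$
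The same holds on alterations, and pull-backs are dual to traces.

Let $\theta\in I(Z_0,M)$. As it is a trace from every large $Z_W$, it kills the kernel of the right vertical arrow. So it extends to the lower right term. We pull this extension back to the lower middle term and extend the result along $a_\infty$. Let $\eta$ be the induced functional on the upper left term. Since $\eta$ factors through every $W$, we have $\eta\in I(W_0,M+cL)$.

By construction $\eta\circ a=\theta\circ b$. This is an equality in
$$\operatorname{Ext}^{c-d}(\mathcal K(-M_0),\omega^\bullet_{W_0})\otimes\widehat R.$$
At $\zeta$ the complex $\mathcal K$ resolves $\kappa(\zeta)$, and the localised equality reads $\Res\eta=\pm\theta$.
\end{proof}

\subsection{Test ideals}

Let $U$ be a normal affine $V$-variety such that $K_U$ is $\Q$-Cartier. Let $x$ be a special point and set $R:=\MO_{U,x}$. For a non-zero fractional ideal $\fa$ and $t\in\Q_{>0}$, we define
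$$\tau_x(\fa^t):=I(W_0,-K_U-t\dv\fa),$$
where $W_0\to\Spec R$ is the normalised blowup of $\fa$. If $\fa\subset R$, then $\tau_x(\fa^t)\subset\widehat R$ by (\ref{e-trace}).

The next result says that $\tau_x(\fa^t)$ is not much smaller than $\fa^t$, with an explicit error.

\begin{prop}\label{p-valuation}
Suppose that $\omega_0=dx_1\wedge\dots\wedge dx_n$ for rational functions $x_a$ on $U$. Let $\Gamma$ be an effective $\Q$-Cartier divisor such that $K_U\leq\Gamma$ and $\dv x_a+\Gamma\geq0$ for all $a$. If $\fc$ is a fractional ideal with $\tau_x(\fa^t)\subset\fc\widehat R$, then
$$\ord_E\fc\leq t\ord_E\fa+(2n+1)\Gamma(E)$$
for every prime divisor $E$ over $U$ with centre $x$.
\end{prop}

\begin{proof}
By Lemma~\ref{l-arc}, it suffices to prove the corresponding inequality for an arc $z:\Spec V'\to U$ with centre $x$. We may assume that, at the generic point of $z$, the $x_a$ are \'etale coordinates and $K_U$, $\Gamma$, $\fa$ and $\fc$ are trivial.

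Let $W_0\to\Spec R$ be a normal projective birational model on which $\fa$ is invertible and $1,x_1,\dots,x_n$ generate an invertible sheaf $\MO(L)$. Then $L\leq\Gamma$. The divisor
$$M:=-K_U-n\Gamma-t\dv\fa$$
is semi-ample, and $I(W_0,M+nL)\subset\tau_x(\fa^t)$.

The arc gives an $F'$-rational point $\zeta$ of $U\otimes_VF'$. Let $K'$ be the function field of the component through $\zeta$, and let $W_0'$ be the normalisation of $W_0$ in $K'$. Choose $\gamma\in V'$ of least valuation such that $\gamma x_a(\zeta)\in V'$ for all $a$. Then $v_z(\gamma)\leq v_z(\Gamma)$, and the functions
$$s_a:=\gamma\,(x_a-x_a(\zeta))\in H^0(W_0',L)$$
are regular parameters at $\zeta$.

We apply Proposition~\ref{p-lift} with $Z_0=\Spec V'$. By the equality case of (\ref{e-trace}), the module $I(Z_0,M)$ contains an element of valuation at most $v_z(\omega_{V'})-v_z(M)$, where $\omega_{V'}\subset F'$ is the inverse different. Since $ds_1\wedge\dots\wedge ds_n=\gamma^n\omega_0$, there is $\eta\in I(W_0',M+nL)$ with
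$$v_z(\eta(\zeta))\leq v_z(\omega_{V'})+nv_z(\Gamma)-v_z(M).$$

Let $\{e_i\}$ be a $V$-basis of $V'$ and let $\{e_i^*\}$ be the dual basis of $\omega_{V'}$. The elements $\eta_i:=\Tr_{K'/K(U)}(e_i\eta)$ belong to $I(W_0,M+nL)\subset\fc\widehat R$, and $\eta=\sum_i\eta_ie_i^*$. Evaluating at $\zeta$, we obtain
$$v_z(\fc)\leq nv_z(\Gamma)-v_z(M)\leq t\,v_z(\fa)+(2n+1)v_z(\Gamma).\qedhere$$
\end{proof}

\subsection{Traces on mild pairs}

\begin{prop}\label{p-mild}
Let $(Y,\Theta)$ be a mild pair and let $y$ be a special point. Then there is an effective divisor $L_y$ on $Y$, not containing $y$, such that
$$1\in\Tr H^0(Y',K_{Y'}-(K_Y+\Theta)+L_y)$$
for every alteration $Y'\to Y$ on which $\Theta$ is Cartier.
\end{prop}

\begin{proof}
We use the notation of Definition~\ref{d-mild}, with $d=n+1$. Set $u_a:=y_a^{1/r_a}$ and $\MO_1:=\MO_{Y,y}[u_1,\dots,u_d]$. Near $y$, write $\Theta'=t\dv c$ with $c\in\MO_{Y,y}$ and $0<t<1$. Since $k$ is infinite, there are $s_1,\dots,s_n\in\MO_1$ such that $\MO_1/(s_1,\dots,s_n)$ is a discrete valuation ring, flat over $V$, in which $c$ has the same order as in $\MO_1$. Let $Z_0$ be its spectrum. It is finite over $V$.

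Let $\overline Y$ be a normal projective closure of $Y$ over $V$, and let $\overline Y_1$ be its normalisation in the fraction field of $\MO_1$. There is a unique point $y'\in\overline Y_1$ over $y$, and its local ring is $\MO_1$. We can therefore find an effective ample Cartier divisor $L$ on $\overline Y$, not containing $y$, such that $s_1,\dots,s_n\in H^0(\overline Y_1,L)$.

The $\Q$-divisor $M:=L-t\dv c$ is ample. By mildness, $\lceil M\rceil$ is zero both on $Z_0$ and on $\overline Y_1$ near $y'$. Proposition~\ref{p-lift}, applied with $R=V$, gives $\eta\in I(\overline Y_1,M+nL)$ whose residue generates $\omega_{Z_0}$. By (\ref{e-trace}) and adjunction, $\eta$ generates $\omega_{\overline Y_1}$ at $y'$.

Set $u:=\prod_au_a^{r_a-1}$. The $\MO_1$-module $\operatorname{Hom}(\MO_1,\MO_{Y,y})$ is generated by the map taking the coefficient of $u$ in the monomial basis. It follows that $g:=\Tr(u\eta)$ generates $\MO_Y(K_Y)$ at $y$. Thus the $\Q$-divisor
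$$N:=\sum_a\Bigl(1-\frac1{r_a}\Bigr)\dv y_a-\dv g-M-nL$$
satisfies $N\geq K_Y+\Theta$ near $y$. Choose $L_y$ so that $N\geq K_Y+\Theta-L_y$ on $Y$.

For any sufficiently large alteration $\overline Y'\to\overline Y_1$, we can write $\eta$ as the trace of some $\eta'\in H^0(\overline Y',K_{\overline Y'}+M+nL)$. Then $u\eta'/g$ is a section of $K_{\overline Y'}-N$ whose trace to $K(Y)$ is $1$. Every alteration of $Y$ is dominated by the restriction of such a $\overline Y'$, so the assertion follows.
\end{proof}

\section{Uniform bounds for dominated pairs}

\subsection{Limit ideals}\label{ss-limit}

Let $U=\Spec A$ be a normal affine $V$-variety such that $K_U$ is $\Q$-Cartier. Let $z:\Spec V'\to U$ be an arc whose generic point is a regular point of $U$. Let $x$ be its centre, and set $R:=\MO_{U,x}$ and $d:=\dim R$.

Fix a uniformiser $\pi$ of $V'$. Let $\p$ be the kernel of the surjection $A[s]\to V'$ that extends $z$ and sends $s$ to $\pi$. The local ring $A[s]_\p$ is regular of dimension $d$. We define the {\em limit ideals} of $z$ by
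$$\fb_\lambda:=\text{the image of $\p^{(\lambda)}$ in }A[s]/(s)=A,$$
where $\p^{(\lambda)}$ is the symbolic power, and $\fb_\lambda:=A$ for $\lambda\leq0$. Note that $\fb_1=\m_x$ and $\fb_\lambda\fb_\mu\subset\fb_{\lambda+\mu}$ for $\lambda,\mu\geq0$.

\begin{lem}\label{l-limit}
For positive integers $\lambda,\mu$ and $t\in\Q_{>0}$, the following hold.
\begin{enumerate}
\item $A/\fb_\lambda$ has length $\binom{\lambda+d-1}{d}$.
\item $\tau_x(\fb_\mu^t)\subset\fb_{\lfloor t\mu\rfloor-d}\widehat R$.
\end{enumerate}
\end{lem}

\begin{proof}
The ring $A[s]/\p^{(\lambda)}$ is local of dimension one, and $s$ is a non-zero-divisor on it. Hence the length of $A/\fb_\lambda$ is the product of the lengths of $A[s]_\p/\p^\lambda A[s]_\p$ and $V'/\pi V'$. This proves (1).

For (2), we use the form $\omega_0\wedge ds$ on $U\times\mathbb A^1$. Apply Proposition~\ref{p-lift} over the local ring at $(x,0)$, to the normalised blowup of $\p^{(\mu)}$, with $L=0$ and the single parameter $s$. It shows that $\tau_x(\fb_\mu^t)$ is contained in the image of $\tau_{(x,0)}((\p^{(\mu)})^t)$ modulo $s$. The blowup of the regular point $\p$ has discrepancy $d-1$. Applying (\ref{e-trace}) on a model that contains its exceptional divisor, we see that $\tau_{(x,0)}((\p^{(\mu)})^t)$ lies in the completion of $\p^{(\lfloor t\mu\rfloor-d)}$.
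\end{proof}

For a non-zero ideal $\fa\subset R$, we set
$$\nu(\fa):=\sup\{\lambda/j\mid j\geq1,\ \fa^j\subset\fb_\lambda R\}.$$
This number is finite. Indeed, if $0\neq g\in\fa$ and $g^j\in\fb_\lambda R$ with $\lambda\geq1$, then
$$\binom{\lambda+d-1}{d}\leq\ell\bigl(R/(g^j,\m_x^\lambda)\bigr)\leq j\,\ell\bigl(R/(g,\m_x^\lambda)\bigr)\leq jC_g\lambda^{d-1}$$
for a constant $C_g$.

We have $\nu(\fa^j)=j\nu(\fa)$ and $\nu(\fa\fa')\geq\nu(\fa)+\nu(\fa')$. If $c$ is integral over $\fa$, then $c^{j+j_0}\in\fa^j$ for some $j_0$ and all $j$, so $\nu(c)\geq\nu(\fa)$. For an effective $\Q$-Cartier $\Q$-divisor $\Xi$, we set $\nu(\Xi):=\nu(c)/l$, where $l\Xi=\dv c$ near $x$.

\begin{prop}\label{p-order}
If $(U,\Xi)$ is dominated, then $\nu(\Xi)\leq d+1$.
\end{prop}

\begin{proof}
Take $U\leftarrow W\to Y$ and $\Theta$ as in Definition~\ref{d-dominated}. Choose an effective Cartier divisor $G$ on $W$ such that $-G$ is ample.

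The fibre $W_x$ is covered by the complements of finitely many of the divisors $L_y$ of Proposition~\ref{p-mild}. After replacing $G$ by a multiple, $-G-L_y$ is globally generated for each of these $y$. Hence there are $g_1,\dots,g_m\in A$ which generate $\MO_W(-G)$ along $W_x$, such that each $g_i$ is a section of $-G-L_y$ for some $y$. Set $\n:=(g_1,\dots,g_m)R$.

Let $W'$ be an alteration of $W$, over a neighbourhood of $x$, on which $K_U$, $\Xi$ and $\Theta$ are Cartier. Compactifying $W'\to Y$, we may regard $W'$ as an open subset of an alteration of $Y$. Multiplying the section given by Proposition~\ref{p-mild} by $g_i$, we get
$$g_i\in\Tr H^0(W',K_{W'}-(K_Y+\Theta)-G)\subset\Tr H^0(W',K_{W'}-K_U-\Xi-G).$$
Write $l\Xi=\dv c$ near $x$ and set $\fa:=c\,\n^l$. We have shown that
$$\n\subset\tau_x(\fa^{1/l}).$$

If $\fa^j\subset\fb_\mu R$, then Lemma~\ref{l-limit}(2) gives $\n\subset\fb_{\lfloor\mu/jl\rfloor-d}R$. Taking the supremum over $\mu/j$, we obtain
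$$\nu(\n)\geq\frac{\nu(\fa)}{l}-d-1\geq\nu(\n)+\nu(\Xi)-d-1.$$
Since $\nu(\n)$ is finite, we can cancel it.
\end{proof}

\subsection{Divisors of bounded multiplicity}

The rest of this section takes place in the following situation.

\begin{assumption}\label{a-local}
$U$ is a normal affine $V$-variety of relative dimension $n\geq1$, and $\omega_0=dx_1\wedge\dots\wedge dx_n$. We are given an effective $\Q$-Cartier $\Z$-divisor $\Gamma$ on $U$ and $\delta\in\Q_{>0}$ such that
\begin{enumerate}
\item $K_U\leq\Gamma$ and $\dv x_a+\Gamma\geq0$ for all $a$, and
\item $(U,\delta\Gamma)$ is dominated.
\end{enumerate}
We set $d:=n+1$ and $\kappa:=2n+1$.
\end{assumption}

\begin{thm}\label{t-small}
There is a constant $C_1$, depending only on $n$ and $\delta$, such that under Assumption~\ref{a-local} every special point $x\in U$ is the centre of a prime divisor $E$ over $U$ with $\Gamma(E)\leq C_1$.
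\end{thm}

\begin{proof}
By Lemma~\ref{l-arc}, there is an arc with centre $x$ whose generic point is regular. Let $\fb_\bullet$ be its limit ideals, viewed in $R=\MO_{U,x}$. Let $\lambda$ be the least integer greater than $2\kappa(d+1)/\delta$, and write $l\Gamma=\dv c$ near $x$.

By Proposition~\ref{p-order}, we have $\nu(c^{2\kappa})<l\lambda$. Hence $c^{2\kappa}$ is not integral over $\fb_\lambda^l$. It follows that the normalised blowup of $\fb_\lambda$ has an exceptional prime divisor $E$ such that
$$e:=\ord_E\fb_\lambda>2\kappa\,\Gamma(E).$$
Its centre is $x$, and it suffices to bound $e$.

Let $j$ be a positive integer. Lemma~\ref{l-limit}(2) gives $\tau_x(\fb_{2j(\lambda+d)}^{1/2j})\subset\fb_\lambda\widehat R$. By Proposition~\ref{p-valuation},
$$\ord_E\fb_{2j(\lambda+d)}\geq2j\,(e-\kappa\,\Gamma(E))\geq je.$$
Thus the ideal $\fa_j:=\{f\in R\mid\ord_Ef\geq je\}$ contains $\fb_{2j(\lambda+d)}$.

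We now bound the colength of $\fa_j$ from below. The divisor $E$ has dimension $d-1$, and generators of $\fb_\lambda$ define a finite morphism from $E$ to a projective space over $k$. So there are $f_1,\dots,f_d\in\fb_\lambda$ of order $e$ along $E$ such that the restrictions of $f_2/f_1,\dots,f_d/f_1$ to $E$ are algebraically independent over $k$. Choose $g_0,\dots,g_{e-1}\in R$ with $\ord_Eg_b\equiv b\pmod e$.

The products $g_bf_1^{\alpha_1}\cdots f_d^{\alpha_d}$ have $k$-linearly independent initial forms in the graded ring of $\ord_E$. Those with $\sum\alpha_a\leq j-j_0$ have order less than $je$, for some $j_0$ independent of $j$. Therefore
$$e\binom{j-j_0+d}{d}\leq\ell(R/\fa_j)\leq\binom{2j(\lambda+d)+d-1}{d}.$$
Letting $j\to\infty$, we get $e\leq(2(\lambda+d))^d$.
\end{proof}

\subsection{Bounded denominators}

\begin{thm}\label{t-denominator}
There is a positive integer $C_2$, depending only on $n$ and $\delta$, with the following property. Under Assumption~\ref{a-local}, let $D$ be a $\Q$-Cartier $\Z$-divisor with $0\leq D\leq\Gamma$, and let $E$ be a prime divisor over $U$ whose centre lies in the special fibre. Then $C_2D(E)\in\Z$.
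\end{thm}

\begin{proof}
Write $D(E)=b/r$ in lowest terms. Let $\lambda$ be the least integer greater than $2\kappa(d+2)/\delta$. It suffices to prove that $r\leq\binom{\lambda+d}{d+1}$. Suppose that this fails.

Shrinking $U$ around the centre of $E$, we may assume that $lD=\dv h$ and $l\Gamma=\dv c$ for a positive integer $l$. Set
$$T:=\Spec\bigoplus_{m\in\Z}T_m,\qquad T_m:=H^0(U,mD)\,w^m,$$
where $w$ is a variable. This is a normal $V$-variety of relative dimension $n+1$. The unit $w^l/h$ makes $T$ finite over $U\times\mathbb G_m$, and $T$ is a $\mathbb G_m$-torsor over the regular locus of $U$. Hence, for the form $\omega_0\wedge dw/w$, the divisor $K_T$ is the pull-back of $K_U$.

First we check that $(T,\frac\delta2\Gamma)$ is dominated. Take $(Y,\Theta)$ as in Definition~\ref{d-dominated} for $(U,\delta\Gamma)$, and an integer $q\geq2/\delta$. Every valuation $v$ with a centre on $T$ has a centre on $Y\times\mathbb P^1$, where $w$ is the coordinate of $\mathbb P^1$. It satisfies $0\leq v(w)=D(v)\leq\Gamma(v)$. Since $K_{Y\times\mathbb P^1}=K_Y-[0]-[\infty]$, we get
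\begin{align*}
\Bigl(K_{Y\times\mathbb P^1}+\Theta+\bigl(1-\tfrac1q\bigr)([0]+[\infty])\Bigr)(v)
&=(K_Y+\Theta)(v)-\frac{v(w)}q\\
&\geq\Bigl(K_T+\frac\delta2\Gamma\Bigr)(v),
\end{align*}
as required.

Next we construct an arc on $T$. Lemma~\ref{l-arc} gives an arc $z:\Spec V'\to U$ with $v_z(D)=b/r$, whose generic point is regular and lies outside $\Supp\Gamma$. Let $x$ be its centre. Let $\pi'$ be an $r$-th root of a uniformiser of $V'$, and set $V'':=V'[\pi']$. Sending $w$ to $\pi'^{\,b}$ lifts $z$ to an arc $\Spec V''\to T$. Let $\p$, $\fb_\bullet$ and $\nu$ be attached to this arc and to $\pi'$, as in Subsection~\ref{ss-limit}.

The homomorphism $\MO(T)[s]\to V''=\bigoplus_{i=0}^{r-1}V'\pi'^{\,i}$ is $\Z/r$-graded, if $s$ has degree one and $T_m$ has degree $bm$. So $\p$ is homogeneous. As $\p$ becomes maximal over $F$, the ideal $\p^{(\lambda)}$ is the contraction of $\p^\lambda\otimes_VF$, and it is homogeneous too. Therefore $\MO(T)/\fb_\lambda$ is $\Z/r$-graded. Its length is $\binom{\lambda+d}{d+1}<r$ by Lemma~\ref{l-limit}(1), so one of its graded pieces vanishes. Since $b$ is prime to $r$, it follows that
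$$T_m\subset\fb_\lambda\quad\text{for some }m\in\Z.$$
In particular, the $\m_x$-primary ideal
$$\fc:=h^mH^0(U,mD)^l+\m_x^{l\lambda}\subset\MO(U)$$
is contained in $\fb_{l\lambda}$.

By (\ref{e-trace}), we have $\tau_x((h^{-m})^{1/l})\subset H^0(U,mD)\,\widehat{\MO}_{U,x}$. Proposition~\ref{p-valuation} shows that
$$\ord_{E'}\fc\leq l\bigl(\ord_{E'}H^0(U,mD)+mD(E')\bigr)\leq l\kappa\,\Gamma(E')=\ord_{E'}(c^\kappa)$$
for every prime divisor $E'$ over $U$ with centre $x$. Hence $c^\kappa$ is integral over $\fc$, and so $\kappa\,\nu(\Gamma)\geq\lambda$. On the other hand, Proposition~\ref{p-order} applied to $(T,\frac\delta2\Gamma)$ gives $\nu(\Gamma)\leq2(d+2)/\delta$. This contradicts the choice of $\lambda$.
\end{proof}

\section{Minimal model program}

Let $B$, $S$ and $(X,\Delta)$ be as in Theorem~\ref{intro-termination}. Let $n$ be the relative dimension of $X$ over $B$. We may assume that $n\geq1$. Fix a transcendence basis $x_1,\dots,x_n$ of $K(X)$ over $K(B)$, and set $\omega_0:=dx_1\wedge\dots\wedge dx_n$.

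For a birational contraction $X\dashrightarrow X'$ and a divisor $D$ on $X$, we denote the push-forward of $D$ by $D_{X'}$. Let $\mathcal M$ be the set of birational contractions from $X$ to $\Q$-factorial normal projective $S$-schemes $X'$ such that
$$K_{X'}+\Delta_{X'}\preceq K_X+\Delta.$$
Two members are identified when the induced birational map between them is an isomorphism. These are the contractions counted in Theorem~\ref{intro-finite}.

The space $N^1(X/S)_\Q$ has finite dimension (\cite[Theorem 3.6]{Kee03}). Fix effective Cartier divisors $D_1,\dots,D_\rho$ that span it, with $D_1$ very ample over $B$, and set $D_0:=D_1+\dots+D_\rho$. By the negativity lemma, push-forward along a birational contraction of $\Q$-factorial projective $S$-schemes induces a surjection on $N^1$, whose kernel is non-zero if a divisor is contracted. So for each $X'\in\mathcal M$ we can fix $a(X')\in\Q^\rho$ such that $\sum_ia_i(X')(D_i)_{X'}$ is ample over $S$.

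\subsection{Uniform estimates}

Let $Y\to X$ be a projective log resolution of $(X,\Delta)$. As $(X,\Delta)$ is klt, there are a reduced simple normal crossing divisor $\Sigma$ on $Y$ and a positive integer $r$ such that
$$K_X+\Delta\preceq K_Y+\Theta_1,\qquad\Theta_1:=\Bigl(1-\frac1r\Bigr)\Sigma.$$

\begin{lem}\label{l-uniform}
There are a $\Z$-divisor $\Gamma\geq D_0$ on $X$, a number $\delta\in\Q_{>0}$, and an effective $\Q$-divisor $\Theta'$ on $Y$ of multiplicity less than $1/r$ at every point, such that the following hold for all $X',X''\in\mathcal M$.
\begin{enumerate}
\item $K_X\leq\Gamma$ and $\dv x_a+\Gamma\geq0$ for all $a$.
\item $K_{X'}+\delta\Gamma_{X'}\preceq K_Y+\Theta_1+\Theta'$.
\item $(D_0)_{X'}\preceq\Gamma_{X''}$, provided that $K_X+\Delta$ is big over $S$ or that $K_{X''}+\Delta_{X''}\preceq K_{X'}+\Delta_{X'}$.
\end{enumerate}
\end{lem}

\begin{proof}
On a model dominating $Y$ and $X'$, set
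$$\sigma_{X'}:=(K_Y+\Theta_1)-(K_{X'}+\Delta_{X'})\geq0.$$
Let $D$ be a divisor on $X$. By bigness, $D\leq\pm m(K_X+\Delta)+P$ for some $m>0$, where $P$ is an $\R$-linear combination of principal divisors and pull-backs of Cartier divisors on $S$. The divisors $P$ and $P_{X'}$ agree on a common model. Pushing the inequality forward, we find $m_D\geq0$ and an effective divisor $G_D$ on $Y$ such that
\begin{equation}\label{e-uniform}
D_{X'}\preceq m_D\,\sigma_{X'}+G_D\qquad\text{for all }X'\in\mathcal M.
\end{equation}
If $K_X+\Delta$ is big over $S$, then we can and do take $m_D=0$.

We apply this to $D_0$, and write $m_0$ and $G_0$ for the result. Take a globally generated divisor $H\geq m_0(K_Y+\Theta_1)+G_0$ on $Y$, with generating sections $f_1,\dots,f_q\in K(X)^\times$. Choose a $\Z$-divisor $\Gamma\geq D_0$ on $X$ that satisfies (1) and
$$\dv f_i+m_0K_X+\Gamma\geq0\qquad\text{for all }i.$$
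These inequalities persist on $X''$, so $H\preceq m_0K_{X''}+\Gamma_{X''}$. Under either hypothesis of (3), we obtain
$$(D_0)_{X'}\preceq m_0\sigma_{X'}+G_0\preceq m_0\sigma_{X''}+G_0\preceq H-m_0K_{X''}\preceq\Gamma_{X''}.$$
Thus (3) holds.

Finally we apply (\ref{e-uniform}) to $\Gamma$. The multiplicities of $G_\Gamma$ at the points of $Y$ are bounded. Choose $\delta$ so small that $\delta m_\Gamma\leq1$ and that $\Theta':=\delta G_\Gamma$ has multiplicity less than $1/r$ everywhere. Then
$$K_{X'}+\delta\Gamma_{X'}\preceq K_{X'}+\Delta_{X'}+\sigma_{X'}+\Theta'=K_Y+\Theta_1+\Theta',$$
which is (2).
\end{proof}

We fix $\Gamma$ and $\delta$ as in Lemma~\ref{l-uniform}. With the constants $C_1$ and $C_2$ attached to $n$ and $\delta$, we define the finite set
$$\mathcal L:=\Bigl(\frac1{C_2}\Z\cap[-C_1,C_1]\Bigr)^\rho.$$

\begin{prop}\label{p-separate}
Let $X'$ and $X''$ be distinct members of $\mathcal M$ which are isomorphic in codimension one. Assume that $(D_0)_{X'}\preceq\Gamma_{X''}$. Then there is $\ell\in\mathcal L$ such that
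$$\ell\cdot a(X')>0\geq\ell\cdot a(X'').$$
\end{prop}

\begin{proof}
A small projective birational morphism onto a normal $\Q$-factorial scheme is an isomorphism. Hence $X''\dashrightarrow X'$ is undefined at some closed point $x\in X''$. By our assumption on $S$, the point $x$ lies over a closed point $b\in B$.

Let $V$ be the completion of the strict henselisation of $\MO_{B,b}$. Its residue field is algebraically closed. The morphism $\Spec V\to B$ is regular and preserves a uniformiser. So base change to $V$ preserves normality, regularity and canonical divisors. At special points it also preserves regular systems of parameters and multiplicities.

Choose a special point $\widetilde x$ of $X''_V$ over $x$. In what follows we keep only the connected component of $X''_V$ through $\widetilde x$, and the components of $X'_V$ and $Y_V$ birational to it. Then $(Y_V,\Theta_1+\Theta')$ is mild, with all $r_a$ equal to $r$. By Lemma~\ref{l-uniform}(1) and (2), the affine open subsets of $X'_V$ and $X''_V$ satisfy Assumption~\ref{a-local}.

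Theorem~\ref{t-small} gives a prime divisor $E$ with centre $\widetilde x$ and $\Gamma_{X''}(E)\leq C_1$. Set
$$\ell_i:=(D_i)_{X''}(E)-(D_i)_{X'}(E)\qquad(1\leq i\leq\rho).$$
Both terms lie between $0$ and $\Gamma_{X''}(E)$. They belong to $\frac1{C_2}\Z$ by Theorem~\ref{t-denominator}, applied to $X''_V$ and to $X'_V$. Hence $\ell\in\mathcal L$.

To determine the signs, we may replace $S$ by an affine neighbourhood of the image of $x$. Set $A':=\sum_ia_i(X')D_i$ and $A'':=\sum_ia_i(X'')D_i$, and let $m$ be a sufficiently divisible positive integer. Since $X'$ and $X''$ are isomorphic in codimension one, corresponding divisors on them have the same global sections.

The sections $f$ of $mA'_{X'}$ embed $X'$ into a projective space over $S$. As sections of $mA'_{X''}$ they all vanish at $x$, because $X''\dashrightarrow X'$ is undefined there. Therefore
$$mA'_{X'}(E)=\max_f(-\ord_Ef)<mA'_{X''}(E),$$
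that is, $\ell\cdot a(X')>0$. The sections $f$ of $mA''_{X''}$ generate it and are also sections of $mA''_{X'}$. Therefore
$$mA''_{X''}(E)=\max_f(-\ord_Ef)\leq mA''_{X'}(E),$$
that is, $\ell\cdot a(X'')\leq0$.
\end{proof}

\subsection{Termination and finiteness of models}

For $X'\in\mathcal M$, we set
$$\mathcal L(X'):=\{\ell\in\mathcal L\mid\ell\cdot a(X')>0\}.$$

\begin{thm}\label{t-termination}
The sequence in Theorem~\ref{intro-termination} is finite.
\end{thm}

\begin{proof}
By the negativity lemma, $K_{X_{i+1}}+\Delta_{X_{i+1}}\preceq K_{X_i}+\Delta_{X_i}$, and the two sides differ (cf. \cite[Lemma 3.38]{KM98}). So the $X_i$ are pairwise distinct members of $\mathcal M$.

Each divisorial contraction lowers the dimension of $N^1$. Hence there is $i_0$ such that all later steps are flips. For $i_0\leq i<j$, Lemma~\ref{l-uniform}(3) and Proposition~\ref{p-separate} show that $\mathcal L(X_i)\neq\mathcal L(X_j)$. The finite set $\mathcal L$ has only finitely many subsets, so the sequence is finite.
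\end{proof}

\begin{thm}\label{t-finite}
If $K_X+\Delta$ is big over $S$, then $\mathcal M$ is finite.
\end{thm}

\begin{proof}
Let $X'\in\mathcal M$, and let $P$ be a prime divisor on $X$ which is not contained in $\Supp\Gamma$. We show that $P$ is not contracted on $X'$. Lemma~\ref{l-uniform}(3), with $X''=X$, gives $(D_1)_{X'}(P)=0$. So the sections of $D_1$ are regular functions at the centre $\xi$ of $P$ on $X'$. As $D_1$ is very ample and does not contain $P$, the ring $\MO_{X,P}$ is a localisation of the algebra generated by these functions. Since it dominates $\MO_{X',\xi}$, the two rings coincide, as claimed.

Thus only components of $\Gamma$ can be contracted, and $\mathcal M$ splits into finitely many classes of models isomorphic in codimension one. By Lemma~\ref{l-uniform}(3) and Proposition~\ref{p-separate}, the map $X'\mapsto\mathcal L(X')$ is injective on each class.
\end{proof}

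\end{document}
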